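\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Barc}{Bar}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{Ideals of complex cobordism that are not Smith ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that not every formal group law comes from a cohomology
theory. At each prime there is an ideal of finite index in $MU_*$
whose quotient is not the homotopy of any $MU$-module spectrum, even
one whose action is given only up to homotopy. There are torsion-free
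examples as well. We also show that a Landweber exact ring spectrum
need not have an $A_\infty$ structure. For each prime $p$ there is an
order $\cO$ in a number field such that $E\otimes\cO$ has no such
structure, for every evenly graded Landweber exact $E$ in which $p$ is
not invertible.
\end{abstract}

\maketitle

\section*{Introduction}

The purpose of an ideal is to have a quotient. Following Jeff Smith,
Hovey~\cite{hovey} defined an ideal of a structured ring spectrum $R$
to be a monoid $I\to R$ for the pushout product. He proved that taking
the cofiber identifies the homotopy theory of these Smith ideals with
that of homomorphisms of structured ring
spectra~\cite[Corollary~4.4]{hovey}. This tells us what an ideal is,
but not which ideals there are. Let us say that a homogeneous ideal
$J$ of $\pi_*R$ \textbf{is a Smith ideal} if some Smith ideal $I\to R$
maps $\pi_*I$ isomorphically onto $J$. Equivalently, the projection
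$\pi_*R\to\pi_*R/J$ is induced by a map of structured ring spectra.

Hovey's paper starts from the fact that the cofiber of $2$ on the
sphere has no unital multiplication. The culprit there is the Hopf
map, and one might hope that nothing of the kind happens when $\pi_*R$
is even and torsion-free. The case that matters most is complex
cobordism. By Quillen's theorem, a map of graded commutative rings
$MU_*\to A$ is the same thing as a graded formal group law over $A$.
So the question of which ideals of $MU_*$ are Smith ideals contains
two older questions. Does every formal group law come from a complex
oriented cohomology theory? When it does, can the theory be
represented by a structured ring spectrum? The first is the classical
realization question, whose history is reviewed in the introduction
to~\cite{strickland}.

There are two main sources of positive answers. Landweber's
theorem~\cite{landweber} realizes the formal group laws that satisfy a
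flatness condition, and in the evenly graded case it gives homotopy
commutative ring spectra~\cite[Section~2]{hovey-strickland}.
Quotients of $MU_*$ by regular sequences are realized by Baas--Sullivan
theory, or by the methods of~\cite{ekmm,strickland}, and
Angeltveit~\cite{angeltveit} proved that the ideals generated by such
sequences are Smith ideals. Hahn and Wilson~\cite{hahn-wilson} removed
the regularity hypothesis, and Burklund~\cite{burklund} constructed
structured quotients of the sphere itself. In those two cases the
homotopy of the quotient is usually not the quotient of the homotopy.
The negative answers that we know of all concern commutativity, either
up to homotopy at the prime $2$~\cite{wurgler,strickland} or in the
$E_\infty$ sense~\cite{goerss,lawson}.

In this paper we answer both questions in the negative, at every prime
and with no commutativity hypothesis. In Theorem~\ref{thm-fgl} we find
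an ideal $J$ of $MU_*$, with $MU_*/J$ free abelian of finite rank, such
that neither $MU_*/J$ nor the finite ring $MU_*/(J,p)$ is the homotopy
of a spectrum on which $MU$ acts up to homotopy. In particular, the
formal group laws over these rings belong to no complex oriented ring
spectrum. It follows that there is a formal group, over a ring that is
finite and free over $\Z$, which belongs to no even periodic ring
spectrum.

In Theorem~\ref{thm-landweber} we find an order $\cO$ in a number
field with the following property. If $E$ is any evenly graded
Landweber exact theory with $E_*/p\neq0$, then the Landweber exact ring
spectrum with coefficients $E_*\otimes\cO$ has no $A_\infty$
structure. This applies to complex cobordism, $K$-theory, Landweber
exact elliptic cohomology and Morava $E$-theory. It gives an ideal in
periodic complex cobordism whose quotient is a homotopy commutative
ring spectrum, and a finite wedge of copies of $KU$, but which is still
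not a Smith ideal.

The first result rests on the fact that Steenrod operations are not
coherently natural in the coefficient group. In
Section~\ref{sec-cubes} we show that this failure can be seen on a
finite cube, and so restricts the homotopy of a structured
$MU$-module. The closest earlier work is that of Sagave~\cite{sagave}.
He relates the realization of structured modules to Mac Lane
cohomology, and shows that the first $k$-invariant of $K$-theory gives
a nonzero class there. A cohomology theory $E$ has no structured action
of $MU$, however. In Section~\ref{sec-fgl} we use the action on
$BP\otimes E$ instead, and we build the cube from powers of the $v_n$
that are unaffected by changes of coordinate.

The second result needs a different obstruction, which we construct in
Section~\ref{sec-square}. Roughly, if $pf$ lies in the square of an
ideal that has been killed, and the quotient is even and torsion-free,
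then $\delta(f)v_1$ is killed mod $p$. Here $\delta$ is the
$p$-derivation associated with a lift of Frobenius. The same operator
governs the $E_2$-quotients in Mao's form of the Hopkins--Mahowald
theorem~\cite{mao}. Its appearance also fits Devalapurkar's
suggestion~\cite{devalapurkar} that Petrov's class~\cite{petrov} is
related to the obstruction to lifting a scheme to
$BP\langle1\rangle/v_1^2$. We do not use these results. In
Section~\ref{sec-landweber} we write down a ring in which the
obstruction is nonzero, and approximate it by an order. A technical
point about centrality is left to an appendix.

Several questions remain. The cube and the order both come from
compactness arguments, and we have no bounds on their size, although
the first ring in Section~\ref{sec-landweber} is completely explicit.
At an odd prime, our non-realizable formal group laws are concentrated
in degrees divisible by $2p-2$. We do not know whether every formal
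group law over a $\Z[1/2]$-algebra comes from a $2$-periodic ring
spectrum up to homotopy. Nor do we know whether a Landweber exact
theory with normal coefficient ring can fail to be $A_\infty$.

Throughout, we work in the $\infty$-category of spectra~\cite{lurie},
with smash product $\otimes$ and unit $S$. A \textbf{structured ring
spectrum} is an $E_1$-ring, or equivalently an $A_\infty$ ring
spectrum. Modules and algebras over ring spectra are structured unless
we say otherwise, and algebras are only assumed to be associative. We
fix a prime $p$ and put $d=2p-2$. We write $v_n\in MU_*$ for the
coefficient of $x^{p^n}$ in the $p$-series, and we use the following
standard facts~\cite{ravenel}. The ring $MU_{(p)*}$ is polynomial on
one generator in each positive even degree, and $v_1,v_2,\dots$ may be
taken among the generators. The ideal $(p,v_1,\dots,v_{n-1})$ is
invariant, and $v_n$ is primitive modulo it. There is a class
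$\widetilde v\in\pi_d(S/p)$ whose Hurewicz image in $MU_*/p$ is $v_1$
and whose Bockstein generates $\pi_{d-1}S_{(p)}\cong\Z/p$.

\section{Cubes of Eilenberg--Mac Lane spectra}\label{sec-cubes}

In this section we find a cube of abelian groups that supports no
Steenrod operation, and we deduce a restriction on the homotopy of an
$MU$-module. By an \textbf{$r$-cube} we mean a functor on the poset of
subsets of $\{1,\dots,r\}$. Cubes of spectra, and maps between them,
are understood to be homotopy coherent.

\begin{lemma}\label{lem-cube}
Let $n\geq2$. There are an integer $r$, an $r$-cube $V$ of finitely
generated free abelian groups, and a vertex $\sigma_0$ with
$V(\sigma_0)=\Z$, such that every map of cubes of spectra
\[
H(V/p)\longrightarrow\Sigma^nH(V/p)
\]
is null at $\sigma_0$.
\end{lemma}

Coherence is essential here. Any Steenrod operation of degree $n$,
tensored with $V/p$, gives a map of cubes in the homotopy category.

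\begin{proof}
Let $\cat{L}$ be the category of finitely generated free abelian
groups, and let $h$ be the functor $L\mapsto H(L/p)$ from $\cat{L}$ to
spectra. Evaluation at $\Z$ identifies the functors from $\cat{L}$ to
spectra that preserve finite direct sums with $H\Z$-modules. This is
the stabilization of the description of connective modules as
product-preserving presheaves on
$\cat{L}\simeq\cat{L}^{\mathrm{op}}$~\cite[Section~7.1.4]{lurie}. The
value at $\Z$ of a natural transformation $h\to\Sigma^nh$ is therefore
an $H\Z$-module map $H\F_p\to\Sigma^nH\F_p$. It is null, because
$\operatorname{Ext}^n_{\Z}(\F_p,\F_p)=0$.

Every small $\infty$-category is a localization of a
poset~\cite[Theorem~6.1]{barwick-kan}. Choose such a localization
$q\colon\cat{Q}\to\cat{L}$, and an element $s_0$ with $q(s_0)=\Z$.
Restriction of functors along $q$ is fully faithful, so every map
$hq\to\Sigma^nhq$ is null at $s_0$.

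We claim that the same is true over some finite subposet
$\cat{Q}_\alpha$ containing $s_0$. Let $Z_\alpha$ be the infinite loop
space of maps $hq\to\Sigma^nhq$ over $\cat{Q}_\alpha$. The space of
maps over $\cat{Q}$ is the cofiltered limit of the $Z_\alpha$. Each
$Z_\alpha$ is a finite limit of spaces of maps $HW\to\Sigma^nHW'$, with
$W$ and $W'$ finite $\F_p$-vector spaces. Since the Steenrod algebra
has finite type, the homotopy groups of $Z_\alpha$ are finite, and they
vanish above degree $n$. Cofiltered systems of finite abelian groups
have no higher derived limits~\cite{jensen}, so
\[
\pi_0\lim Z_\alpha\cong\lim\pi_0Z_\alpha.
\]
Suppose that every $\pi_0Z_\alpha$ contained a class that is not null
at $s_0$. These classes would form a cofiltered system of nonempty
finite sets, and its limit would be nonempty. This contradicts the
previous paragraph and proves the claim.

Finally, embed this $\cat{Q}_\alpha$ in the cube of its subsets by
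sending $s$ to $\{t\mid t\leq s\}$. Let $V$ be the left Kan extension
of $q$ in abelian groups, divided by its torsion. The embedding is
fully faithful, so $V$ restricts to $q$. We take $\sigma_0$ to be the
image of $s_0$.
\end{proof}

From now on, $r$, $V$ and $\sigma_0$ are fixed as in
Lemma~\ref{lem-cube}, with $n=d+1$. Suppose $x_1,\dots,x_r\in MU_*$
have degrees divisible by $d$, and write
$n(\sigma)=\sum_{i\in\sigma}|x_i|$. If $X$ is an $MU$-module, then
multiplication by the $x_i$ makes the groups
\[
(\Pi_jX)(\sigma)=\pi_{n(\sigma)+j}X
\]
into an $r$-cube $\Pi_jX$.

\begin{proposition}\label{prop-cube}
Suppose $X$ is an $MU$-module whose homotopy groups are killed by $p$
and concentrated in degrees divisible by $d$. Then the identity of
$V/p$ does not factor through the map of cubes
$v_1\colon\Pi_0X\to\Pi_dX$.
\end{proposition}

\begin{proof}
Suppose we have $\iota\colon V/p\to\Pi_0X$ and
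$\kappa\colon\Pi_dX\to V/p$ with $\kappa v_1\iota=1$. Tensor the $r$
arrows $x_i\colon MU\to\Sigma^{-|x_i|}MU$ with each other and with $X$
over $MU$. The result is a cube of spectra
$\sigma\mapsto\Sigma^{-n(\sigma)}X$ whose homotopy groups are the
$\Pi_jX$. These vanish for $0<j<d$, and Postnikov truncation is
functorial, so the first $k$-invariant of the connective cover is a map
of cubes
\[
k\colon H\Pi_0X\longrightarrow\Sigma^{d+1}H\Pi_dX.
\]
By Lemma~\ref{lem-cube}, the composite $\kappa k\iota$ is null at
$\sigma_0$.

We now work at that vertex. Put $Y=\Sigma^{-n(\sigma_0)}X$ and
$m=\iota(1)\in\pi_0Y$. Let $Z$ be the pullback of
$\tau_{[0,d]}Y\to H\pi_0Y$ along $\iota$. We have a cofiber sequence
\[
\Sigma^dH\pi_dY\longrightarrow Z\longrightarrow H\F_p
\xrightarrow{\,k\iota\,}\Sigma^{d+1}H\pi_dY.
\]
Since $\kappa k\iota$ is null, $\kappa$ extends to a map
$Z\to\Sigma^dH\F_p$.

On the other hand, $pm=0$, so $m$ extends to a map $S/p\to Y$. This
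factors through an $MU$-module map $MU/p\to Y$, and so it carries
$\widetilde v$ to $v_1m$. The induced map $S/p\to H\pi_0Y$ is
determined by its effect on $\pi_0$, so it factors through $\iota$.
Hence $S/p\to\tau_{[0,d]}Y$ lifts to $Z$. The composite
\[
S^d\xrightarrow{\ \widetilde v\ }S/p\longrightarrow Z
\longrightarrow\Sigma^dH\F_p
\]
is $\kappa(v_1m)=1$. But $H^d(S/p;\F_p)=0$, since $d\geq2$. This is a
contradiction.
\end{proof}

\section{A formal group law with no cohomology theory}\label{sec-fgl}

In this section we place the cube $V$ inside a quotient ring of
$MU_*$. We ask very little of a realization.

\begin{definition}
A graded $MU_*$-module $N$ is \textbf{realizable} if there is a
spectrum $E$, with a map $MU\otimes E\to E$ that is associative and
unital up to homotopy, such that $\pi_*E\cong N$ as $MU_*$-modules.
\end{definition}

For example, if $MU\to E$ is a map of ring spectra up to homotopy,
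then $\pi_*E$ is realizable, whether or not $E$ is commutative.

\begin{theorem}\label{thm-fgl}
For every prime $p$ there is a homogeneous ideal $J$ of $MU_*$ such
that $A=MU_*/J$ is a free abelian group of finite rank, and none of the
$MU_*$-modules $A$, $A_{(p)}$ and $A/p$ is realizable. They remain
non-realizable after tensoring with $\Z[u^{\pm1}]$, where $|u|=2p-2$.
In particular, neither $J$ nor $(J,p)$ is a Smith ideal.
\end{theorem}

We first give a criterion for non-realizability. Put
\[
x_i=v_{i+1}^{\,p^i}\qquad(0\leq i\leq r),
\]
so that $x_0=v_1$. Define a graded module over
$\Z[x_0,\dots,x_r]/(x_0^2,\dots,x_r^2)$ by
\[
M=\Z[x_0]/(x_0^2)\otimes
\bigoplus_{\sigma\subseteq\{1,\dots,r\}}\Sigma^{n(\sigma)}V(\sigma).
\]
For $i\geq1$, the element $x_i$ acts on $V(\sigma)$ by the structure
map to $V(\sigma\cup\{i\})$ if $i\notin\sigma$, and by zero otherwise.
Since $|x_{i+1}|\geq2|x_i|$, distinct subsets of $\{x_0,\dots,x_r\}$
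have distinct total degrees. Therefore
\begin{equation}\label{eq-degrees}
M_{n(\sigma)}=V(\sigma)\quad\text{and}\quad
M_{n(\sigma)+d}=x_0V(\sigma).
\end{equation}

\begin{proposition}\label{prop-criterion}
Let $N$ be an $MU_*$-module, concentrated in degrees divisible by $d$,
on which $p$ acts either injectively or as zero. Suppose that each
$x_i^2$ kills $N/p$, and that a shift of $M/p$ is a retract of $N/p$ as
a graded $\F_p[x_0,\dots,x_r]$-module. Then $N$ is not realizable.
\end{proposition}

\begin{proof}
Suppose $E$ realizes $N$. Recall that $BP$ can be constructed as an
$MU$-module~\cite{ekmm,strickland}. Then $BP\otimes E$ is an
$MU$-module through its first factor, however incoherent the action on
$E$ may be. Consider the commutative ring
\[
\Gamma=\pi_*(BP\otimes MU)=BP_*\otimes_{MU_*}MU_*MU,
\]
with its two units $\eta_L,\eta_R\colon MU_*\to\Gamma$. The $p$-local
cells of $BP$ have dimensions divisible by $d$. Hence $\Gamma$ is a
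free $MU_{(p)*}$-module through $\eta_R$, on a basis that contains $1$
and lies in degrees divisible by $d$. Since the cells are even, the
action on $E$ also gives an isomorphism
\[
\Gamma\otimes_{MU_*}N\cong\pi_*(BP\otimes E).
\]
The tensor product is formed with $\eta_R$, and the structured action
of $MU$ induces the action through $\eta_L$.

Let $X=BP\otimes E$ if $pN=0$, and let $X=BP\otimes E/p$ otherwise. In
either case $\pi_*X=\Gamma\otimes_{MU_*}N/p$, which is killed by $p$
and concentrated in degrees divisible by $d$. For the action through
$\eta_R$, it has $N/p$ as a retract.

We claim that $\eta_L(x_i)$ and $\eta_R(x_i)$ act in the same way on
$\pi_*X$. There are elements $c_j\in\Gamma$ with
\[
\eta_L(v_{i+1})\equiv\eta_R(v_{i+1})+
\sum_{0\leq j<i}c_j\,\eta_R(v_{j+1})\pmod p.
\]
Raising this to the power $p^i$, we get
\[
\eta_L(x_i)\equiv\eta_R(x_i)+
\sum_{0\leq j<i}c_j^{p^i}\,\eta_R(x_j)^{p^{i-j}}\pmod p.
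\]
The sum acts as zero, because $p^{i-j}\geq2$. This proves the claim.

After suspending $X$, we conclude that $M/p$ is a retract of $\pi_*X$
for the structured action of $x_0,\dots,x_r$. By~\eqref{eq-degrees},
the identity of $V/p$ then factors through
$v_1\colon\Pi_0X\to\Pi_dX$. This contradicts
Proposition~\ref{prop-cube}.
\end{proof}

A square-zero extension now gives a non-realizable formal group law. To
get a quotient of $MU_*$, we write each generator of $M$ as a product
of two polynomial generators.

\begin{proof}[Proof of Theorem~\ref{thm-fgl}]
Let
\[
C=\Z_{(p)}[v_1,\dots,v_{r+1}]/(x_0^2,\dots,x_r^2).
\]
This is finite and free over
$\Z_{(p)}[x_0,\dots,x_r]/(x_0^2,\dots,x_r^2)$, with a basis containing
$1$. Let $M'$ be the $C$-module obtained from $M$ by extension of
scalars. Then $M'$ is finite and free over $\Z_{(p)}$, and it has
$M_{(p)}$ as a retract, compatibly with the $x_i$.

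Choose a homogeneous basis $m_1,\dots,m_k$ of $M$. Let $\ell$ be a
multiple of $d$ larger than $|v_{r+1}|$ and all the $|m_j|$. Let $y_j$
and $y_j'$ be the polynomial generators of $MU_{(p)*}$ in degrees
\[
|y_j|=|m_j|+j\ell\quad\text{and}\quad|y_j'|=(2k+1-j)\ell.
\]
These generators are distinct from each other and from
$v_1,\dots,v_{r+1}$. Define a graded commutative $C$-algebra
\[
A'=C\oplus\bigoplus_{j=1}^k(Cy_j\oplus Cy_j')\oplus
\Sigma^{(2k+1)\ell}M'
\]
by setting $y_jy_j'=m_j$, and declaring all other products among the
$y_j$, the $y_j'$ and the elements of $M'$ to be zero. Sending the
remaining polynomial generators to zero, we get a surjection
$MU_{(p)*}\to A'$.

Let $J$ be the kernel of $MU_*\to A'$. Then $A=MU_*/J$ is torsion-free,
of finite type and bounded above, so it is free of finite rank. It is
concentrated in degrees divisible by $d$, and $A_{(p)}=A'$. Each of the
modules in the statement now satisfies the hypotheses of
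Proposition~\ref{prop-criterion}.
\end{proof}

At the prime $2$, we can forget the grading.

\begin{corollary}\label{cor-periodic}
There is a formal group, over a commutative ring that is finite and
free over $\Z$, which is not isomorphic to the formal group of any even
periodic ring spectrum.
\end{corollary}

\begin{proof}
Take $p=2$, and let $A^\circ$ be the ungraded ring underlying $A$, with
its formal group law. Suppose $E$ is even periodic, with
$\pi_0E=A^\circ$ and with this formal group. The given coordinate
determines an isomorphism $\pi_*E\cong A^\circ[u^{\pm1}]$ and a ring
map $MU\to E$ sending $z\in MU_{2j}$ to $\bar zu^j$. Multiplying
$A_{2j}$ by $u^j$ then gives an isomorphism of $MU_*$-modules
$A\otimes\Z[u^{\pm1}]\cong\pi_*E$, contrary to Theorem~\ref{thm-fgl}.
\end{proof}

\section{The square of an ideal in a structured ring
spectrum}\label{sec-square}

In this section we find a relation that holds in structured ring
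spectra, but that can fail in ring spectra up to homotopy.

\begin{definition}
A structured ring spectrum $R$ is \textbf{admissible} if the ring
$\pi_*R$ is commutative, torsion-free and concentrated in even degrees.
In this case we write $v_1$ for the image of $\widetilde v$ in
$\pi_d(R/p)=\pi_dR/p$.
\end{definition}

This agrees with the usual $v_1$ for any complex orientation of $R$.
The connective cover and the $p$-completion of $R$ are again
admissible, since $\pi_n(R^\wedge_p)$ is the $p$-adic completion of
$\pi_nR$. Neither operation changes $\pi_dR/p$.

Let $P$ be a polynomial ring over $\Z$ in finitely many variables. Let
$P_n$ be obtained by adjoining $p^n$th roots of the variables, and let
$P_\infty=\bigcup_nP_n$. Write $\phi$ for the endomorphism of
$P_\infty$ that raises each monomial to the $p$th power, and put
\[
\delta(f)=\frac{\phi(f)-f^p}{p}.
\]

\begin{theorem}\label{thm-square}
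Suppose $R$ is admissible, and $\rho\colon P_\infty\to\pi_0R$ is a ring
homomorphism with kernel $J$. If $f\in P_\infty$ satisfies $pf\in J^2$,
then
\[
\rho(\delta f)\,v_1=0\quad\text{in }\pi_dR/p.
\]
\end{theorem}

The hypothesis implies $\rho(f)=0$, since $\pi_0R$ is torsion-free. An
associative ring spectrum can kill an element without killing its
power operations. We will show that, in the situation of the theorem,
it must kill all those power operations on $f$ that are defined in an
$E_3$-ring.

Let $F$ be the free $E_3$-ring on a class $y$ of degree $0$. It is
graded by \textbf{weight}, with $y$ in weight $1$. The summand of
weight $k$ is $\Sigma^\infty_+K_k$, where $K_k$ is the space of
unordered configurations of $k$ points in $\mathbb{R}^3$. The category
of $F$-modules is $E_2$-monoidal, so we can speak of $F$-algebras. The
projection onto weight $0$ makes $S$ into one.

If $C$ is an $F$-algebra and $c\in\pi_nC$, we \textbf{attach a cell}
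along $c$ by forming the pushout of $C$ and $F$ over the free
$F$-algebra on a class of degree $n$. This class maps to $c$ in $C$ and
to $0$ in $F$. An algebra map $C\to R$ extends over the cell if and
only if it kills $c$, and the homotopy classes of extensions then form
a torsor under $\pi_{n+1}R$. The following lemma uses the method by
which Burklund finds cell structures in~\cite[Section~2]{burklund}.

\begin{lemma}\label{lem-cells}
The graded $F$-algebra $S$ is the colimit of a sequence
\[
F=C_0\longrightarrow C_1\longrightarrow C_2\longrightarrow\cdots,
\]
where $C_k$ is obtained from $C_{k-1}$ by attaching one cell, along a
class of degree $2k-2$ and weight $k$.
\end{lemma}

\begin{proof}
All algebras in this proof are $S$ in weight $0$ and vanish in negative
weights, so they are canonically augmented. For such an $F$-algebra
$C$, put
\[
\overline C=S\otimes_FC\quad\text{and}\quad
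\Barc C=S\otimes_{\overline C}S.
\]
We use two properties of this construction. First, the reduced bar
construction is the suspension of the derived indecomposables, so
attaching a cell of weight $k$ to $C$ changes $\Barc C$ only in weight
$k$. Second, suppose $C\to C'$ is an equivalence in weights less than
$k$, with cofiber $Y$ in weight $k$. The skeletal filtrations of the
bar constructions show that the same is true of
$\overline C\to\overline{C'}$, and that $\Barc C\to\Barc C'$ has
cofiber $\Sigma Y$ in weight $k$.

Now $\Barc S$ is the double bar construction of $F$. The double bar
construction of the free $E_3$-algebra on an object is the free
$E_1$-algebra on its double suspension~\cite[Section~13]{gkrw}. So
$\Barc S$ is $S^{2k}$ in weight $k$.

Suppose we have constructed $C_{k-1}$, and that $C_{k-1}\to S$ is an
equivalence in weights less than $k$. By the first property,
$\Barc C_{k-1}$ vanishes in weight $k$. By the second, the cofiber of
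$C_{k-1}\to S$ is $S^{2k-1}$ in weight $k$. Thus $C_{k-1}$ is
$S^{2k-2}$ in weight $k$. Attaching a cell along a generator cones off
this sphere and leaves the lower weights alone, so $C_k\to S$ is an
equivalence through weight $k$.
\end{proof}

\begin{proposition}\label{prop-factor}
Let $B$ be an $E_\infty$-ring, and let $R$ be a $B$-algebra whose
homotopy is even and torsion-free. Suppose $pf=\sum_ia_ib_i$ in
$\pi_0B$, where the $a_i$ and $b_i$ map to zero in $\pi_0R$. Regard $R$
as an $F$-algebra through the $E_3$-map $F\to B$ that sends $y$ to $f$.
Then there is a map of $F$-algebras $S\to R$.
\end{proposition}

\begin{proof}
We begin by constructing a map to the rationalization $R_\Q$. Let $W$
be the rational vector space with basis $\{\alpha_i,\beta_i\}$, placed
in degree $0$ and weight $1/2$. The polynomial ring $D$ on $W$ is a
free rational $E_\infty$-ring, so there is an $E_\infty$-map
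$D\to B_\Q$ sending $\alpha_i$ to $a_i/p$ and $\beta_i$ to $b_i$. There
is also a graded $E_3$-map $F\to D$ sending $y$ to
$\sum\alpha_i\beta_i$. Since $F$ is free, the composite
$F\to D\to B_\Q$ is homotopic, as an $E_3$-map, to $F\to B\to B_\Q$.

Let $U$ be the graded $D$-algebra obtained from $D$ by attaching cells
along all the $\alpha_i$ and $\beta_i$. By hypothesis there is a
$D$-algebra map $U\to R_\Q$. As a differential graded algebra, $U$ is
$D\otimes T(\Sigma W)$, where $T$ denotes the tensor algebra and the
differential carries $\Sigma W$ identically to $W$. This is the
enveloping algebra of the differential graded Lie algebra
\[
\mathfrak g=W\oplus\operatorname{Lie}(\Sigma W),
\]
in which $W$ is central and the second summand is free. The
differential vanishes on brackets, so $H_*\mathfrak g$ is spanned by
the brackets of length at least two. Over $\Q$, homology commutes with
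the formation of enveloping algebras~\cite[Appendix~B]{quillen}. Since
$\Sigma W$ has degree $1$ and weight $1/2$, the weight $k$ part of
$\pi_*U$ is concentrated in degree $2k$. In particular, it vanishes in
degree $2k-2$. By Lemma~\ref{lem-cells}, there is a map of graded
$F$-algebras $S\to U$. Forgetting weights, we get a map of $F$-algebras
$\psi\colon S\to R_\Q$.

We now construct compatible $F$-algebra maps $C_k\to R$ whose
composites to $R_\Q$ are homotopic to the restrictions of $\psi$. Given
$C_{k-1}\to R$, the image in $\pi_{2k-2}R$ of the next attaching class
vanishes rationally, because $\psi$ is defined on $C_k$. Since this
group is torsion-free, the image is zero, and our map extends over
$C_k$. The two resulting maps $C_k\to R_\Q$ differ by an element of
$\pi_{2k-1}R_\Q=0$, so the induction continues. The colimit is the
required map.
\end{proof}

We apply this with $B$ the spherical monoid ring on the monomials of
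$P_\infty$. This is a connective $E_\infty$-ring with
$\pi_0B=P_\infty$.

\begin{proof}[Proof of Theorem~\ref{thm-square}]
We may assume that $R$ is connective and $p$-complete.
Proposition~\ref{prop-central} then makes $R$ into a $B$-algebra whose
unit induces $\rho$. By Proposition~\ref{prop-factor}, the composite
$F\to B\to R$ factors through $F\to S$, so it is null on the summand
$\Sigma^\infty_+K_p$. In other words, the total power operation
$\cat{P}(f)\in B^0(B\Sigma_p)$ maps to zero in $R^0(K_p)$.

To compute $\cat{P}(f)$, restrict it to the cyclic subgroup $\Z/p$, and
let $\tr(1)$ be the transfer of $1$ from the trivial subgroup. The
addition formula for power operations~\cite[Chapter~VIII]{bmms} says
that
\[
\cat{P}(f+f')=\cat{P}(f)+\cat{P}(f')+
\frac{(f+f')^p-f^p-f'^p}{p}\,\tr(1).
\]
The expression $\phi(f)-\delta(f)\tr(1)$ obeys the same formula, so its
difference from $\cat{P}(f)$ is additive in $f$. If $m$ is a monomial,
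then $\cat{P}(m)$ is the constant class $m^p$, because the monomials
form a discrete commutative monoid. So the difference vanishes on
monomials, and hence everywhere.

Let $\theta$ be the stable cohomotopy class of $B\Sigma_p$ obtained by
transferring $1$ along the standard $p$-fold covering. It restricts to
$\tr(1)$, and restriction to $\Z/p$ is injective in any $p$-local
cohomology theory. Since $\rho(f)=0$, we have
$\rho(\phi f)=p\rho(\delta f)$. The image of $\cat{P}(f)$ in
$R^0(B\Sigma_p)$ is therefore $\rho(\delta f)(p-\theta)$, and so
\begin{equation}\label{eq-vanishing}
\rho(\delta f)\,(\theta-p)=0\quad\text{in }\widetilde R^0(K_p).
\end{equation}

Localized at $p$, the spectrum $\Sigma^\infty K_p$ is the Moore
spectrum $\Sigma^{d-1}S/p$ formed by the bottom two cells of
$\Sigma^\infty B\Sigma_p$~\cite[Chapter~III]{clm}. For $p=2$ this just
says that $K_2\simeq\mathbb{R}P^2$. The Kahn--Priddy
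theorem~\cite{kahn-priddy} says that
$\theta-p\colon\Sigma^\infty B\Sigma_p\to S$ is surjective on $p$-local
homotopy in positive degrees. Its restriction to the bottom cell
therefore generates $\pi_{d-1}S_{(p)}$. By duality, maps from
$\Sigma^{d-1}S/p$ to a spectrum $Y$ correspond to elements of
$\pi_d(Y/p)$. Under this correspondence, the restriction of $\theta-p$
to $K_p$ is a unit multiple of $\widetilde v$ plus the reduction of a
class in $\pi_dS$. The latter class is torsion, so it dies in
$\pi_dR$. Thus~\eqref{eq-vanishing} says that $\rho(\delta f)v_1=0$.
\end{proof}

\section{A Landweber exact theory with no structured
product}\label{sec-landweber}

In this section we show that the relation in Theorem~\ref{thm-square}
is incompatible with Landweber exactness over a suitable ring. Recall
that an $MU_*$-algebra is \textbf{Landweber exact} if
$p,v_1,v_2,\dots$ acts on it as a regular sequence, for every prime
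$p$. Such an algebra is torsion-free, and $v_1$ acts injectively on its
reduction mod $p$. If $E$ is an evenly graded Landweber exact ring
spectrum and $\cO$ is a torsion-free commutative ring, then
$E_*\otimes\cO$ is again Landweber exact. We write $E\otimes\cO$ for
the corresponding homotopy commutative ring spectrum.

\begin{theorem}\label{thm-landweber}
For every prime $p$ there are an order $\cO$ in a number field and a
nonzero element $g\in\cO/p$ with the following properties.
\begin{enumerate}
\item If $R$ is admissible and $\cO\to\pi_0R$ is a ring homomorphism,
then $gv_1=0$ in $\pi_*R/p$.
\item If $E$ is an evenly graded Landweber exact ring spectrum with
$E_*/p\neq0$, then $E\otimes\cO$ is not isomorphic, as a ring spectrum
up to homotopy, to a structured ring spectrum.
\end{enumerate}
\end{theorem}

The order cannot be too simple. If $\cO=\Z[t]/(h)$, then
$KU\otimes\cO$ is the quotient of an even $E_\infty$-ring $KU[t]$ by a
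regular element, so it is structured by~\cite{angeltveit}.

We begin with an explicit ring. It is modelled on Koblitz's example of
an ideal without divided powers~\cite[Section~3]{berthelot-ogus}. Let
$m=2p^2-1$, and let
\begin{align*}
P&=\Z[x_1,\dots,x_m,y_1,\dots,y_m,s,w,w'],\\
G&=\Q[x_1,\dots,x_m,y_1,\dots,y_m,s]/(x_i^2,\ y_i^2,\ s^{p+1}).
\end{align*}
Put $e=\sum_ix_iy_i$. Map $P$ to $G$ by fixing the $x_i$, the $y_i$ and
$s$, and by
\[
w\longmapsto\frac{se}{p},\qquad w'\longmapsto\frac{e^{p-1}}{p}.
\]
Let $\Lambda$ be the image and $I$ the kernel. The ring $\Lambda$ is
torsion-free and generated by finitely many nilpotent elements, so it
is finite and free over $\Z$. Let $g=(ww')^p\in\Lambda$.

\begin{lemma}\label{lem-example}
There is an element $f\in P$ such that $pf\in I^2$ and $\delta(f)$ maps
to $g$. Furthermore, $g\notin p\Lambda$.
\end{lemma}

\begin{proof}
Since $e^p\equiv\sum x_i^py_i^p\pmod p$, we can define $f\in P$ by
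\[
pf=(pw-se)(pw'-e^{p-1})-s\sum_ix_i^p\,y_i^p.
\]
The right side lies in $I^2$. The elements $\phi(x_i)$ and $\phi(e)$
map to zero in $\Lambda$, so $p\phi(f)$ maps to $p^2g$. As $f$ maps to
zero, $\delta(f)$ maps to $g$.

For $\sigma\subseteq\{1,\dots,m\}$, write
$z_\sigma=\prod_{i\in\sigma}x_iy_i$. Let $\lambda\colon G\to\Q$ be the
linear map that sends $s^pz_\sigma$ to $1$ when $\sigma$ has $p^2$
elements, and sends all other monomials to zero. The group $\Lambda$ is
spanned by the elements $\mu w^iw'^j$, where $\mu$ is a monomial of
$G$. Such an element is killed by $\lambda$ unless $i\leq p$ and
$\mu=s^{p-i}z_\sigma$, where $\sigma$ has cardinality
\[
k=p^2-i-j(p-1)=(p-i)+(p-1)(p-j).
\]
In that case the element is $s^pz_\sigma e^{p^2-k}/p^{i+j}$. Counting
ordered choices of $p^2-k$ distinct indices outside $\sigma$, we find
\[
\lambda(\mu w^iw'^j)=\frac{(m-k)!}{(m-p^2)!\,p^{i+j}}.
\]
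The element $g$ is the case $i=j=p$ and $k=0$. So $\lambda(g)\neq0$,
and
\[
\frac{\lambda(\mu w^iw'^j)}{\lambda(g)}
=\frac{p^{(p-i)+(p-j)}}{(2p^2-1)(2p^2-2)\cdots(2p^2-k)}.
\]
For $1\leq t\leq p^2$, the integers $2p^2-t$ and $t$ have the same
$p$-adic valuation. The denominator therefore has the valuation of
$k!$, which is at most
\[
\frac{k}{p-1}\leq(p-i)+(p-j).
\]
Hence $\lambda(\Lambda)\subseteq\Z_{(p)}\lambda(g)$, and so
$g/p\notin\Lambda$.
\end{proof}

For $n\leq\infty$, put $\Lambda_n=\Lambda\otimes_PP_n$. This is a free
$\Lambda$-module with a basis containing $1$, so $g$ is nonzero in
$\Lambda_n/p$. Theorem~\ref{thm-square} and Lemma~\ref{lem-example}
already show that $E\otimes\Lambda_\infty$ is not structured, for $E$
as in Theorem~\ref{thm-landweber}. To pass to an order, we need two
more lemmas.

\begin{lemma}\label{lem-finite}
There is an integer $n\geq1$ such that $gv_1=0$ in $\pi_*R/p$, for
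every admissible $R$ and every ring homomorphism
$\Lambda_n\to\pi_0R/p^n$.
\end{lemma}

\begin{proof}
Suppose there is a counterexample $R_n$ for each $n$. Choose a
nonprincipal ultrafilter $\cat{U}$ on the positive integers, and form
the structured ring spectrum
\[
R=\operatorname*{colim}_{T\in\cat{U}}\ \prod_{n\in T}R_n.
\]
Each homotopy group of $R$ is the ultraproduct of the corresponding
homotopy groups of the $R_n$, and the same holds modulo $p^k$. In
particular, $R$ is admissible. For fixed $j$ and $k$, we have maps
$\Lambda_j\to\pi_0R_n/p^k$ for all large $n$, and hence a map
$\Lambda_j\to\pi_0R/p^k$. These are compatible as $j$ and $k$ vary, so
they give a ring homomorphism
\[
\Lambda_\infty\longrightarrow\lim_k\pi_0R/p^k=\pi_0(R^\wedge_p).
\]
The class $gv_1$ in $\pi_d(R^\wedge_p)/p=\pi_dR/p$ is nonzero, because
it is nonzero in every factor. This contradicts
Theorem~\ref{thm-square} and Lemma~\ref{lem-example}.
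\end{proof}

\begin{lemma}\label{lem-order}
For each integer $n\geq1$ there is an order $\cO$ in a number field
with $\cO/p^n\cong\Lambda_n/p^n$.
\end{lemma}

\begin{proof}
The algebra $\Lambda_n\otimes\Q=G\otimes_PP_n$ is obtained from $\Q$ by
successively adjoining roots of monic polynomials. Write it as
\[
\Q[t_1,\dots,t_k]/(h_1,\dots,h_k),
\]
where $h_j\in\Q[t_1,\dots,t_j]$ is monic of degree $n_j$ in $t_j$, and
has degree less than $n_i$ in $t_i$ for $i<j$. Any algebra with a
presentation of this shape has a basis consisting of the monomials of
degree less than $n_j$ in each $t_j$. Its structure constants are
polynomials in the coefficients of the $h_j$.

We can make the quotient a field by a $p$-adically arbitrarily small
change in these rational coefficients. Indeed, suppose the first $j-1$
polynomials have been changed so as to define a number field $L$. By
weak approximation, there are monic polynomials over $L$, arbitrarily
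close to $h_j$ over $L\otimes\Q_p$, that are Eisenstein at a chosen
prime of $L$ not dividing $p$. We replace $h_j$ by one of them.

We thus have a new product on the vector space $\Lambda_n\otimes\Q$,
with the same unit, that makes it a number field. Let
$1,e_1,\dots,e_l$ be a $\Z$-basis of $\Lambda_n$. If the change is
small enough, the new structure constants in this basis lie in
$\Z_{(p)}$ and agree with the old ones mod $p^n$. Choose a positive
integer $c\equiv1\pmod{p^n}$ that clears their denominators. Then
$1,ce_1,\dots,ce_l$ span the required order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-landweber}]
Take $n$ from Lemma~\ref{lem-finite} and $\cO$ from
Lemma~\ref{lem-order}, and regard $g$ as a nonzero element of
$\cO/p\cong\Lambda_n/p$. A ring homomorphism $\cO\to\pi_0R$ induces one
from $\Lambda_n$ to $\pi_0R/p^n$, and this proves~(1).

If $E\otimes\cO$ were structured, it would be admissible, and we would
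have $gv_1=0$ in $E_*/p\otimes_{\F_p}\cO/p$. But $v_1$ acts injectively
on this ring, and $g$ is nonzero in it because $E_*/p\neq0$. This
proves~(2).
\end{proof}

Finally we return to ideals. Let
$MUP=\bigvee_{k\in\Z}\Sigma^{2k}MU$ be periodic complex cobordism.

\begin{corollary}\label{cor-mup}
There is a map $MUP\to KU\otimes\cO$ of homotopy commutative ring
spectra that is surjective on homotopy, and whose kernel on homotopy is
not a Smith ideal.
\end{corollary}

\begin{proof}
A ring map $MUP\to KU\otimes\cO$ is the same as a coordinate on the
multiplicative formal group over $\cO$. The ring $\pi_0MUP$ is the
Lazard ring, with polynomial generators $z_1,z_2,\dots$. Replace the
standard coordinate $t$ by $t+\sum_jc_jt^{j+1}$. If $j+1$ is not a
prime power, then the image of $z_j$ is $\pm c_j$ plus a polynomial in
$c_1,\dots,c_{j-1}$~\cite[Appendix~2]{ravenel}. Choosing the $c_j$ in
turn, we can arrange that the images of the $z_j$ include a basis of
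$\cO$. The map is then surjective on homotopy.

If its kernel were a Smith ideal, the quotient would be an admissible
$R$ with $\pi_0R=\cO$, in which $v_1$ is a unit mod $p$. This
contradicts Theorem~\ref{thm-landweber}(1).
\end{proof}

\appendix
\section{Central elements with $p$-power roots}\label{sec-appendix}

In this appendix we supply the algebra structure used in the proof of
Theorem~\ref{thm-square}. An element that is central in $\pi_*R$ need
not be central in $R$ in any coherent sense. The purpose of the roots
in $P_\infty$ is to remove the difference. Spherical monoid rings with
$p$-power roots play a similar role in~\cite{bms}. As before, $B$ is
the spherical monoid ring on the monomials of $P_\infty$.

\begin{proposition}\label{prop-central}
Let $R$ be a connective structured ring spectrum with $p$-complete
homotopy groups, and let $\rho\colon P_\infty\to\pi_0R$ be a ring
homomorphism whose image is central in $\pi_*R$. Then $R$ underlies a
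$B$-algebra whose unit induces $\rho$.
\end{proposition}

\begin{proof}
Let $Y$ be the fiber of $B\otimes_{B\otimes B}B\to B$. The mod $p$
homology of $B\otimes_{B\otimes B}B$ is the Hochschild homology of
$P_\infty/p$ over $\F_p$. This is the colimit of the algebras of
differential forms on the polynomial rings $P_n/p$. The transition maps
send the variables to $p$th powers, so they kill all forms of positive
degree. Hence $Y$ has no mod $p$ homology. Since $Y$ is bounded below,
$p$ acts invertibly on it.

We lift the Postnikov tower of $R$ to a tower of $B$-algebras. The
homomorphism $\rho$ makes $H\pi_0R$ into a $B$-algebra. Suppose that
$R'=\tau_{\leq n-1}R$ has been made into a $B$-algebra, and let
$N=\Sigma^{n+1}H\pi_nR$. By~\cite[Corollary~7.4.1.28]{lurie}, the ring
$\tau_{\leq n}R$ is the pullback of the zero section and another
section
\[
\eta\colon R'\longrightarrow R'\oplus N
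\]
of the trivial square-zero extension. The left and right actions of
$P_\infty$ on $\pi_nR$ agree, so $\pi_nR$ is a module over
$\pi_0(R'\otimes_BR'^{\mathrm{op}})$. Thus $R'\oplus N$ is a
$B$-algebra, and the zero section is a $B$-algebra map. It suffices to
refine $\eta$ to a $B$-algebra map over $R'$.

By adjunction, $\eta$ is a $B$-algebra map $B\otimes R'\to R'\oplus N$
over $R'$, and we must extend it along the action map
$B\otimes R'\to R'$. The obstruction is a bimodule map to $\Sigma N$
from the relative cotangent complex of the action map. For associative
algebras, it follows from~\cite[Theorem~7.3.5.1]{lurie} that this
complex is the fiber of the multiplication
\[
R'\otimes_{B\otimes R'}R'\longrightarrow R'.
\]
The source is $(B\otimes_{B\otimes B}B)\otimes_BR'$, so the fiber is
$Y\otimes_BR'$. Now $p$ acts invertibly on this bimodule and $\Sigma N$
is $p$-complete, so the obstruction vanishes.

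The forgetful functor from $B$-algebras to structured ring spectra
preserves limits. So $\tau_{\leq n}R$ is a $B$-algebra over $R'$, and
the limit of the resulting tower is a $B$-algebra whose underlying ring
spectrum is $R$.
\end{proof}

\end{document}
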